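\documentclass[aps,prl,reprint]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Proof of Long-Range Order in the Dipolar XXZ Ferromagnet at Finite Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spin-1/2 XXZ ferromagnet with $1/r^3$ couplings on the square lattice breaks its $U(1)$ symmetry at low positive temperature, for every anisotropy between the XY point and the Heisenberg point. The temperature range and the lower bound on the order parameter are uniform in the anisotropy. Away from the Heisenberg point, the order also survives a small density of arbitrarily placed vacancies and weak longitudinal disorder. Spin wave theory predicts this order, but reflection positivity is not available in this range. Our proof combines the diamagnetic inequality with measurements of block spins, and its numerical estimates can be checked by hand.
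\end{abstract}

\maketitle

A two dimensional magnet with short-range couplings cannot break a continuous symmetry at positive temperature \cite{mw}. Couplings that decay as $1/r^3$ escape this theorem \cite{bruno}, and they arise naturally between polar molecules \cite{gorshkov} and Rydberg atoms. Peter, M\"uller, Wessel and B\"uchler \cite{peter} predicted from linear spin wave theory that the dipolar spin-1/2 XXZ model has an easy-plane ferromagnetic phase with true long-range order at finite temperature. Such order has since been studied with Rydberg arrays \cite{chen} and quantum Monte Carlo \cite{sbierski}, and has been identified as a resource for spin squeezing \cite{block}.

Rigorous results cover less. Classical rotators with these couplings order \cite{kunz}. For quantum spins, the standard tool is reflection positivity \cite{dls}, which extends to power laws \cite{fils}. It applies at the XY point and for antiferromagnetic Ising coupling, but not when all three couplings are ferromagnetic \cite{speer,bu}. Recently, spontaneous magnetization was proved for the isotropic nearest neighbor ferromagnet in $d\ge3$ \cite{openai}. For isotropic power laws in $d=2$, the spin wave free energy has been established \cite{klippel}. Closest to our method is the work of Mishra and Senthilkumar \cite{mishra} on Hubbard and Heisenberg antiferromagnets. They propagate order over dyadic scales using local spin measurements and bounded phases in a positive path representation. Their starting estimate comes from a nearby reflection positive model, and their positive temperature results require $d\ge4$. We know of no proof of order for the dipolar model between the XY and Heisenberg points.

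Here, we give a proof for this entire interval. It does not expand in the anisotropy or the inverse spin, and it uses no reflection positive reference model. An energy estimate gives order on blocks of $10\times10$ sites. A single inequality, applied with two different measurements, then carries the order to all scales.

We place spins 1/2 with Pauli matrices $X_x,Y_x,Z_x$ on the square $\Lambda=\{1,\dots,N\}^2$ with free boundaries, and consider
\begin{equation}
H=-\sum_{x<y}J(x-y)\,(X_xX_y+Y_xY_y+\Delta Z_xZ_y),
\label{H}
\end{equation}
with $J(r)=|r|^{-3}$. The sum runs over unordered pairs. Up to the unit of energy, this is the model of Ref.~\cite{peter} with $\Delta=\cot\theta$, and $0\le\Delta\le1$ corresponds to $5\pi/4\le\theta\le3\pi/2$. For a set $B$ of sites we write $m^X_B=|B|^{-1}\sum_{x\in B}X_x$, and likewise for $Y$ and $Z$. The Gibbs state at temperature $T$ is $\av{\cdot}$. At $T=0$ it is the uniform mixture of the ground states.

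{\bf Theorem 1.} {\it There are constants $T_0,c>0$ such that, for all $0\le\Delta\le1$ and $0\le T\le T_0$,}
\begin{equation}
\liminf_{N\to\infty}\av{(m^X_\Lambda)^2}\ge c .
\label{lro}
\end{equation}
{\it Moreover, the free energy per site in a field $-h\sum_xX_x$ obeys $f(h)\le f(0)-c\,|h|\sin1$, so the spontaneous magnetization is positive.}

We also allow two kinds of imperfection. A vacancy is a site whose spin is removed from $H$ and from the sums in $m_B$, while the normalization $|B|$ is kept. A longitudinal perturbation is an operator $V=\sum_SV_S$, where $V_S$ is a real function of the $Z_x$ with $x\in S$. Its strength is $\sup_x\sum_{S\ni x}\|V_S\|$. Random fields and changes of the Ising couplings are examples.

{\bf Theorem 2.} {\it There is a constant $\delta_0>0$ with the following property. Let $0\le\Delta<1$ and $\delta=\delta_0(1-\Delta)$. For each $N$, introduce any set of at most $\delta N^2$ vacancies and add any longitudinal perturbation of strength at most $\delta$. Then Eq.~(\ref{lro}) holds for $0\le T\le\delta$.}

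Two properties of the dipolar interaction enter the proofs. First, the dispersion $\epsilon_q=\sum_{r\ne0}J(r)e^{iqr}$ obeys
\begin{equation}
9.033<\epsilon_0<9.034,\qquad \epsilon_q>-2.65 .
\label{eps}
\end{equation}
Second, $J$ dominates a mean-field coupling within squares of any side $L$. Define
\[
w_L(r)=L^{-4}(L-|r_1|)_+(L-|r_2|)_+ ,
\]
which sums to one over $\mathbb Z^2$. Then
\begin{equation}
K_L(r):=\frac{9.4}{L}\,w_L(r)\le J(r)\qquad(r\neq0).
\label{K}
\end{equation}
Both facts, and Propositions 1--3 below, are proved in the supplementary information.

{\it Energy gain from aligning blocks:}
Suppose that distant blocks point in different directions. We can measure these directions and adjust the phases of the long bonds so that the blocks appear aligned. This lowers the energy. However, no choice of phases lowers the equilibrium free energy, by the diamagnetic inequality \cite{simon}. The gain is therefore limited by the cost of the measurement, as in the second law with feedback \cite{sagawa}.

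To make this precise, write $\sigma_x=X_x+iY_x$ and $\re A=(A+A^\dagger)/2$. Consider any finite system with
\[
H=-\sum_{x<y}J_{xy}\re\,\sigma_x^\dagger\sigma_y+D,
\]
where $J_{xy}\ge0$ and $D$ is diagonal in the $Z$ basis. Let $F$ be its free energy at temperature $T\ge0$. Let $M_1,\dots,M_n$ satisfy $\sum_oM_o^\dagger M_o=\sum_oM_oM_o^\dagger=1$. In a state $\rho$, the outcome $o$ has probability $\pi_o$ and leaves the state $\rho_o=M_o\rho M_o^\dagger/\pi_o$. Put $\rho'=\sum_o\pi_o\rho_o$. Finally, choose $0\le K_{xy}\le J_{xy}$ and unit complex numbers $v_x$ that may depend on $o$, and set
\[
G_o=\sum_{x<y}K_{xy}\re\big[(v_x\bar v_y-1)\,\sigma_x^\dagger\sigma_y\big].
\]

{\bf Lemma.} {\it With $S$ the von Neumann entropy,}
\begin{multline}
\sum_o\pi_o\Tr\rho_oG_o\le\Tr(\rho'-\rho)H+T\ln n\\
+\big[\Tr\rho H-TS(\rho)-F\big].
\label{key}
\end{multline}

{\it Proof.} The operator $H-G_o$ has the same diagonal as $H$. Its hopping amplitudes $J_{xy}-K_{xy}+K_{xy}v_x\bar v_y$ have modulus at most $J_{xy}$. By the Trotter formula, the entries of $e^{-(H-G_o)/T}$ are bounded in modulus by those of $e^{-H/T}$. Hence the free energy of $H-G_o$ is at least $F$, and by continuity also at $T=0$. The variational principle gives
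\[
\Tr\rho_o(H-G_o)-TS(\rho_o)\ge F .
\]
Average over $o$ and use $\sum_o\pi_oS(\rho_o)\ge S(\rho')-\ln n$. Since the map $\rho\mapsto\rho'$ is unital, $S(\rho')\ge S(\rho)$, and Eq.~(\ref{key}) follows. \hfill$\square$

{\it Order on ten lattice spacings:}
We call a state $\omega$ on $\mathbb Z^2$ symmetric if it is invariant under translations and under spin rotations about the $Z$ axis. For such a state, put
\[
a(r)=\omega(X_0X_r)=\omega(Y_0Y_r),\qquad d(r)=\omega(Z_0Z_r).
\]
Let $e_0$ be the ground state energy per site of Eq.~(\ref{H}) in the limit $N\to\infty$. The excess energy per site of $\omega$ is
\[
\eta=-\tfrac12\sum_{r\ne0}J(r)\,[2a(r)+\Delta d(r)]-e_0\ge0 .
\]
The order on a square $B$ of side $\ell$ is measured by
\[
g(\ell)=\omega\big[(m_B^X)^2+(m_B^Y)^2\big]=2\sum_rw_\ell(r)a(r).
\]
From now on $0\le\Delta\le1$.

{\bf Proposition 1.} {\it A symmetric state has $g(10)\ge0.44$ if either (i) $\Delta<1$ and $\eta\le0.0015\,(1-\Delta)$, or (ii) $\eta\le3\times10^{-4}$ and $d(r)\le a(r)$ for all $r$.}

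The proof subtracts $K_{10}$ from $J$ and bounds the remaining energy by that of one spin coupled to all the others, following Anderson \cite{anderson}. Without order on ten lattice spacings, the energy would then be too high.

{\it From small to large blocks:}
Next, we apply the Lemma at $T=0$ to a weak measurement with two outcomes per block and spin component. Its energy cost per site is only of order $\ell^{-4}$.

{\bf Proposition 2.} {\it For every symmetric state and all integers $\ell\ge10$ and $L\ge100$,}
\begin{equation}
g(L)\ge0.35\,g(\ell)^2-\frac{2L}{\ell^4}-L\eta .
\label{rec}
\end{equation}

Each use of Eq.~(\ref{rec}) squares the order parameter, but it raises the length almost to the fourth power. The growth of the length wins once $\ell g(\ell)$ exceeds a threshold slightly above four. Proposition 1 supplies the value $4.4$. Explicitly, let $\ell_0=10$, $g_0=0.44$, and
\[
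\ell_{n+1}=\lceil g_n^2\ell_n^4/12\rceil,\qquad g_{n+1}=0.18\,g_n^2 .
\]
The product $y_n=g_n\ell_n$ obeys $y_{n+1}\ge0.015\,y_n^4$. Since $0.015\times4.1^3>1$, we find
\[
y_n\ge4.1\,(4.4/4.1)^{4^n}\ge4.4 .
\]
In particular, $\ell_n\ge10$ and $\ell_{n+1}\ge y_n^2\ell_n^2/12>100$. On the other hand, $g_n\ge0.079^{\,2^n}$. Because $\ell_n\ge y_n$, it follows that
\begin{equation}
g_n\,\ell_n^{1/12}\to\infty .
\label{slow}
\end{equation}
Furthermore,
\[
\frac{2\ell_{n+1}}{\ell_n^4}\le g_n^2\Big(\frac16+\frac{2}{y_n^2\ell_n^2}\Big)\le0.168\,g_n^2 .
\]
By Eq.~(\ref{rec}), $g(\ell_n)\ge g_n$ therefore implies $g(\ell_{n+1})\ge g_{n+1}$, provided that
\begin{equation}
\eta\le0.002\,g_n^2/\ell_{n+1}.
\label{etasmall}
\end{equation}

{\it From large blocks to the whole sample:}
At positive temperature, Eq.~(\ref{etasmall}) allows only finitely many steps. The remaining scales are covered by a finite-size criterion. Let $\Gamma_N(L)$ be the average of $\av{(m_Q^X)^2}$ over all squares $Q\subset\Lambda$ of side $L$.

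{\bf Proposition 3.} {\it There is an absolute constant $C_0$ with the following property. Allow arbitrary vacancies and any longitudinal perturbation of strength at most one. Then, for $T\le1$ and $L\ge100$,}
\[
\liminf_{N\to\infty}\av{|m^X_\Lambda|}\ge\liminf_{N\to\infty}\Gamma_N(L)-C_0L^{-1/12}.
\]

Here the Lemma is applied to the Gibbs state itself, and we measure a sparse random sample of spins. Doubling the block size then loses a summable amount of magnetization. Schemes of this type go back to Dyson \cite{dyson} and to Newman and Schulman \cite{ns}. In our setting the Lemma takes the place of their monotonicity arguments.

{\it Proof of the theorems:}
By Eq.~(\ref{slow}), we can fix $n\ge1$ such that
\[
\sqrt c:=g_n/2-\ell_n^{-2}-C_0\ell_n^{-1/12}>0 .
\]
Let $\eta_*$ be the smallest of $3\times10^{-4}$ and the numbers $0.002\,g_j^2/\ell_{j+1}$ with $j<n$. Set $T_0=\eta_*$ and $\delta_0=\eta_*/60$.

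Take a sequence of volumes along which $\Gamma_N(\ell_n)$ tends to its lower limit. Average the Gibbs states over translations and pass to a convergent subsequence. The limit $\omega$ is a symmetric state. Since $J$ is summable, its energy per site is the limit of $\av H/N^2$.

In Theorem 1, the entropy per site is at most $\ln2$, so $\eta\le T\ln2\le\eta_*$. We also have $d\le a$, by a standard argument \cite{bu}. In a suitable basis with all $Y_x$ diagonal, both operators $X_xX_y\pm Z_xZ_y$ have nonnegative entries. For $|\Delta|\le1$ the same is then true of $e^{-H/T}$, whence $\av{X_xX_y-Z_xZ_y}\ge0$. Thus case (ii) of Proposition 1 applies.

In Theorem 2, we put a decoupled spin on each vacancy. The Hamiltonian then differs from Eq.~(\ref{H}) by at most $(3\epsilon_0+1)\delta N^2$ in norm. Hence
\[
\eta\le(6\epsilon_0+2+\ln2)\,\delta\le\eta_*(1-\Delta),
\]
and case (i) applies. The added spins contribute at most $\ell_n^{-2}$ to $\Gamma_N(\ell_n)$.

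In both cases, $n$ steps of the recursion give $g(\ell_n)\ge g_n$. Therefore $\liminf\Gamma_N(\ell_n)\ge g_n/2-\ell_n^{-2}$. Proposition 3 yields $\liminf\av{|m_\Lambda^X|}\ge\sqrt c$, and Eq.~(\ref{lro}) follows from the Cauchy--Schwarz inequality. The bound on $f(h)$ is derived at the end of the supplementary information. \hfill$\square$

We close with the limits of the result. The constants $T_0$, $c$ and $\delta_0$ are computable but extremely small. The theorems establish the ordered phase; they give no useful estimate of the critical temperature, and they do not prove the correlation exponents predicted in Ref.~\cite{peter}. The range $\Delta<0$, where reflection positivity is available, is treated here only as a weak perturbation of $\Delta=0$. In particular, the possible intermediate phase next to the Ising antiferromagnet remains open.

\section*{Supplementary information}

{\it Lattice sums:}
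The first part of Eq.~(\ref{eps}) follows from the classical factorization
\[
\epsilon_0=4\zeta(\tfrac32)\sum_{k\ge0}\frac{(-1)^k}{(2k+1)^{3/2}}=9.0336\ldots
\]
For the second part, write $|r|^{-3}=2\pi^{-1/2}\int_0^\infty t^{1/2}e^{-t|r|^2}dt$. The lattice Fourier transform of $e^{-t|r|^2}$ is a product of two theta functions. By the Jacobi triple product, each is positive and minimal at $q_j=\pi$. Thus $\epsilon_q\ge\epsilon_{(\pi,\pi)}$. The even sublattice is a square lattice of spacing $\sqrt2$, so $\epsilon_{(\pi,\pi)}=(2^{-1/2}-1)\epsilon_0>-2.65$.

Equation (\ref{K}) amounts to $9.4\,\psi\le1$ on $[0,1]^2$, where $\psi(u)=|u|^3(1-u_1)(1-u_2)$. On the boundary, $\psi\le27/256$. An interior critical point satisfies $3u_j(1-u_j)=|u|^2$ for $j=1,2$. Then either $u_1=u_2=3/5$, or $u_1+u_2=1$ and $u_1u_2=1/5$. In both cases $\psi<0.1$. Finally, $9.4\times27/256<1$.

{\it One spin coupled to many:}
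For summable weights $p(r)\ge0$, $r\neq0$, with total $P$, let
\[
A=\sum_rp(r)(X_0X_r+Y_0Y_r).
\]
We need two facts, and by truncation it suffices to prove them for finitely many sites. The first is
\begin{equation}
P\le\|A\|\le P+\max_rp(r).
\label{star}
\end{equation}
The lower bound comes from the state polarized along $X$. For $k$ weights equal to one, $A=2(|{\uparrow}\rangle\langle{\downarrow}|_0\otimes S^-+{\rm h.c.})$, where $S^-$ lowers the total spin of the $k$ sites. Since $\|S^-\|\le(k+1)/2$, we have $\|A\|\le k+1$. Integrating this bound over the level sets of $p$ gives Eq.~(\ref{star}).

The second fact concerns adding one site of weight $p$. We claim that the new operator $A'$ obeys
\begin{equation}
\|A'\|\le p+\sqrt{\|A\|^2+p^2}\le\|A\|+p+\frac{p^2}{2P}.
\label{add}
\end{equation}
Write $A=|{\uparrow}\rangle\langle{\downarrow}|_0\otimes W+{\rm h.c.}$, where $\|W\|=\|A\|$. Decompose a unit vector according to the $Z$ values of site $0$ and of the new site, and call the norms of its four components $n_{\uparrow\uparrow},\dots,n_{\downarrow\downarrow}$. The expectation of $A'$ is bounded in modulus by
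\[
2\|A\|\,(n_{\uparrow\uparrow}n_{\downarrow\uparrow}+n_{\uparrow\downarrow}n_{\downarrow\downarrow})+4p\,n_{\uparrow\downarrow}n_{\downarrow\uparrow}.
\]
The largest eigenvalue of this quadratic form is $p+(\|A\|^2+p^2)^{1/2}$. The last step in Eq.~(\ref{add}) uses $\|A\|\ge P$.

Now take $p=J-K_{10}$, so that $0\le p\le J$ and
\[
P=\epsilon_0-0.94\times0.99>8.1 .
\]
We begin with all sites with $|r|^2\ge8$, for which Eq.~(\ref{star}) bounds the excess of the norm over the total weight by $8^{-3/2}$. We then add the other twenty sites one at a time, from the outside in, using Eq.~(\ref{add}). At each step, the weight already present is at least $8.1$ minus the sum of $J$ over the sites still missing. The contributions are listed in Table~\ref{tab}, and their sum gives
\begin{equation}
\|A\|\le P+0.532 .
\label{532}
\end{equation}

\begin{table}[t]
\begin{ruledtabular}
\begin{tabular}{ccccc}
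$|r|^2$&sites&$p^2\le$&weight present $\ge$&excess $\le$\\
\hline
$\ge8$&&&&0.0442\\
5&8&1/125&1.47&0.0218\\
4&4&1/64&2.18&0.0144\\
2&4&1/8&2.68, 3.03, 3.39, 3.74&0.0791\\
1&4&1&4.1, 5.1, 6.1, 7.1&0.3724
\end{tabular}
\end{ruledtabular}
\caption{\label{tab}Contributions to the excess $\|A\|-P$ for the weights $p=J-K_{10}$.}
\end{table}

{\it Proof of Proposition 1:}
In this part and the next, sums over $r$ exclude $r=0$. The swap of two spins has norm one, so
\[
u(r):=1-2a(r)-d(r)\ge0 .
\]
Put $E=2\sum Ja$ and $U=\sum Ju$. Equation (\ref{star}) gives $E\le\epsilon_0+1$. The state polarized along $X$ shows that $e_0\le-\epsilon_0/2$, and hence $\sum J(2a+\Delta d)\ge\epsilon_0-2\eta$. Eliminating $d$, we obtain
\begin{equation}
(1-\Delta)(E-\epsilon_0)\ge\Delta U-2\eta .
\label{var}
\end{equation}
Next, split $J=p+K_{10}$ in the definition of $E$. Since $g(10)=0.02+2\sum w_{10}a$, Eq.~(\ref{532}) gives
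\[
E\le P+0.532+0.94\,[g(10)-0.02],
\]
that is,
\[
g(10)\ge1.01-\frac{0.532+\epsilon_0-E}{0.94}.
\]
In case (i), Eq.~(\ref{var}) yields $\epsilon_0-E\le0.003$, and so $g(10)\ge0.44$.

Case (ii) with $\Delta\le0.8$ is contained in case (i). For $\Delta>0.8$, Eq.~(\ref{var}) gives $U\le(1-\Delta+2\eta)/\Delta<0.26$. By Eq.~(\ref{K}), $\sum w_{10}u\le U/0.94<0.28$. The hypothesis $d\le a$ implies $2a\ge\frac23(1-u)$. Therefore
\[
g(10)\ge0.02+\tfrac23\,(0.99-0.28)>0.44 .
\]
\hfill$\square$

{\it Proof of Proposition 2:}
Let $\Lambda$ be tiled by blocks $B$ of side $\ell$, and let $\rho$ be the restriction of $\omega$ to $\Lambda$. We use the Lemma at $T=0$ with $K=K_L$, divide by $|\Lambda|$, and let $N\to\infty$ at fixed $\ell$ and $L$. Boundary terms vanish in this limit, and the bracket in Eq.~(\ref{key}) tends to $\eta$.

On every block we first measure with the operators
\begin{equation}
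M_\pm=\frac{\cos(m_B^X/2)\pm\sin(m_B^X/2)}{\sqrt2},
\label{M}
\end{equation}
and call the outcome $\tau_B=\pm1$. We then do the same with $m_B^Y$ on every block, with outcome $\tau_B'$. For $x\in B$ we choose $v_x=(\tau_B+i\tau_B')/\sqrt2$. Note that
\[
M_+^2+M_-^2=1,\qquad M_+^2-M_-^2=\sin m_B^X .
\]
Averaged over its outcomes, the first measurement rotates each block about the $X$ axis by $\pm\vartheta$, with $\vartheta=\ell^{-2}$ and independent uniform signs. The second does the same about the $Y$ axis. Put $s=\sin^2\vartheta\le\ell^{-4}$ and $t=2s-s^2$.

We first bound the energy cost. The rotations about $X$ leave the $XX$ correlations unchanged. Within a block they mix the $YY$ and $ZZ$ correlations with weights $1-s$ and $s$. Between blocks they multiply both by $1-s$. The rotations about $Y$ act in the same way with $X$ and $Y$ exchanged. Altogether, the correlations $XX+YY$ and $ZZ$, initially $2a$ and $d$, change by
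\begin{equation}
\begin{array}{ll}
-t(a-d)\ \text{ and }\ t(a-d)&\text{within a block},\\
-2sa\ \text{ and }\ -td&\text{between blocks}.
\end{array}
\label{change}
\end{equation}
A fraction $\varphi(r)=\ell^2w_\ell(r)$ of the pairs with displacement $r$ lies within a block. The energy per site thus changes by
\begin{multline*}
\frac t2\sum J\big[\Delta(1-\varphi)(a+d)+(1-\Delta)(a-\varphi d)\big]\\
+\frac{s^2}2\sum J(1-\varphi)a .
\end{multline*}
We have $a\le1$, and $a+d\le1$ because $2a+d\le1$ and $d\le1$. The function $\varphi d$ is positive definite and equals one at the origin. Hence $\sum J\varphi d$ is an average of $\epsilon_q$, and
\[
\sum J(a-\varphi d)\le\tfrac12(\epsilon_0+1)+2.65<\epsilon_0 .
\]
The cost per site is therefore at most $\frac12(t+s^2)\epsilon_0=s\epsilon_0$.

We now bound the gain. Write $\bar v_x\sigma_x=\tilde X_x+i\tilde Y_x$ with Hermitian $\tilde X_x,\tilde Y_x$. The number of squares $Q$ of side $L$ containing both $x$ and $y$ is $L^4w_L(x-y)$. Consequently,
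\[
G_o=\frac{9.4}{2L}\sum_Q\big[(m_Q^{\tilde X})^2+(m_Q^{\tilde Y})^2-(m_Q^X)^2-(m_Q^Y)^2\big].
\]
Here $Q$ runs over all squares meeting $\Lambda$, and sites outside $\Lambda$ contribute zero. The terms $x=y$ cancel. Let $\mu$ be the expectation of $\tilde X_x$ after the measurements, averaged over sites and outcomes. By the Cauchy--Schwarz inequality, the first two terms contribute at least $\mu^2$ per square. By Eq.~(\ref{change}), the measurements change each $XX+YY$ correlation by at most $4s$. The Lemma now gives
\begin{equation}
\frac{9.4}{2L}\big[\mu^2-g(L)-4s\big]\le s\epsilon_0+\eta .
\label{gain}
\end{equation}

It remains to estimate $\mu$, which is the expectation of $(\tau_Bm_B^X+\tau_B'm_B^Y)/\sqrt2$. We use $m\sin m\ge m^2\sin1$ for $|m|\le1$. The second measurement multiplies $m_B^X$ by $\cos\vartheta$. The expectation of $\tau_Bm_B^X$ is thus
\[
\cos\vartheta\;\omega(m_B^X\sin m_B^X)\ge\tfrac12(1-s)\,g(\ell)\sin1 .
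\]
The expectation of $\tau_B'm_B^Y$ is that of $m_B^Y\sin m_B^Y$ after the first measurement. That measurement maps $(m_B^Y)^2$ to $(1-s)(m_B^Y)^2+s(m_B^Z)^2$, so the same lower bound holds. Since $s\le10^{-4}$,
\[
\mu^2\ge\tfrac12(1-s)^2g(\ell)^2\sin^21\ge0.35\,g(\ell)^2 .
\]
Insert this into Eq.~(\ref{gain}). For $L\ge100$ we have $2\epsilon_0L/9.4+4<2L$, and Eq.~(\ref{rec}) follows. \hfill$\square$

{\it Proof of Proposition 3:}
The letter $C$ denotes absolute constants, and sums over sites omit the vacancies. Let $\ell_*=\lceil\sqrt L\rceil$. For large $N$, choose $k$ such that $\ell=\lfloor N/2^k\rfloor$ lies in $[\ell_*,2\ell_*)$. Let $\Lambda'\subset\Lambda$ be a corner square of side $2^k\ell$. It misses at most a fraction $2/\ell$ of $\Lambda$. For $R=2^j\ell$ with $0\le j\le k$, tile $\Lambda'$ by blocks of side $R$, and let $b(R)$ be the average of $\av{|m_B^X|}$ over these blocks. We claim that, for $j<k$,
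\begin{equation}
b(2R)\ge b(R)-CR^{-1/6}.
\label{double}
\end{equation}

Set $p=R^{-4/3}$. Give the occupied sites of $\Lambda'$ independent labels $\xi_x=1,i,0$ with probabilities $p,p,1-2p$. In the Gibbs state, measure $X_x$ projectively where $\xi_x=1$ and $Y_x$ where $\xi_x=i$. Call the results $s_x=\pm1$, and for each block of side $R$ define
\[
z_B=\frac1{pR^2}\sum_{x\in B}\xi_xs_x,\qquad m_B=m_B^X+im_B^Y .
\]
We write $\mathbb E$ for the average over labels and outcomes, and $\av{\cdot}_o$ for the state after the measurement.

The number $z_B$ is an accurate estimate of $m_B$. On the measured state, $\re z_B-m_B^X$ acts as
\[
R^{-2}\sum_{x\in B}\big(p^{-1}{\bf 1}_{\xi_x=1}-1\big)X_x .
\]
Averaged over outcomes, the measurement erases $\av{X_xX_y}$, $x\ne y$, if either label is $i$, and otherwise preserves it. Since
\[
\mathbb E\big[(p^{-1}{\bf 1}_{\xi=1}-1){\bf 1}_{\xi\ne i}\big]=p,\quad
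\mathbb E\,(p^{-1}{\bf 1}_{\xi=1}-1)^2\le p^{-1},
\]
we obtain $\mathbb E\av{(\re z_B-m_B^X)^2}_o\le p^2+1/(pR^2)$. The same holds for the imaginary part. Hence $\kappa_B^2=\av{(m_B-z_B)^\dagger(m_B-z_B)}_o$ obeys $\mathbb E\kappa_B^2\le CR^{-2/3}$. Using $\|m_B\|\le2$ and $|z_B|\le2+\kappa_B$, we find for $B\ne B'$ that
\begin{align}
\mathbb E\,\big|\av{m_B^\dagger m_{B'}}_o-\bar z_Bz_{B'}\big|
&\le\mathbb E\,(2\kappa_B+2\kappa_{B'}+\kappa_B\kappa_{B'})\nonumber\\
&\le CR^{-1/3}.
\label{approx}
\end{align}

Each block of side $2R$ has four children. Let $K_{xy}=(3R)^{-3}$ if $x$ and $y$ lie in different children of the same parent, and $K_{xy}=0$ otherwise. Then $K\le J$. For $x\in B$ choose $v_x=v_B=z_B/|z_B|$, with $v_B=1$ if $z_B=0$.

We apply the Lemma for fixed labels and then average over them. The bracket in Eq.~(\ref{key}) vanishes for the Gibbs state. Each measured site changes the energy by at most $2(3\epsilon_0+1)$ and adds $\ln2$ to $\ln n$. The averaged right-hand side is thus at most $Cp|\Lambda'|$. There are $|\Lambda'|/4R^2$ parents, and each pair of children carries the coupling $(3R)^{-3}R^4$. From now on $\mathbb E$ also averages over parents, and sums over $B$ run over the four children. We obtain
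\[
\mathbb E\sum_{B<B'}\re\big[(v_B\bar v_{B'}-1)\av{m_B^\dagger m_{B'}}_o\big]\le CpR=CR^{-1/3}.
\]
By Eq.~(\ref{approx}), it follows that
\[
\mathbb E\sum_{B<B'}\big(|z_B||z_{B'}|-\re\,\bar z_Bz_{B'}\big)\le CR^{-1/3}.
\]
Put $\chi_B=\re z_B$. By the Cauchy--Schwarz inequality in the plane, each summand is at least $|\chi_B\chi_{B'}|-\chi_B\chi_{B'}$. Moreover,
\begin{align*}
2\sum_{B<B'}\big(|\chi_B\chi_{B'}|-\chi_B\chi_{B'}\big)
&=\Big(\sum_B|\chi_B|\Big)^2-\Big(\sum_B\chi_B\Big)^2\\
&\ge\Big(\sum_B|\chi_B|-\Big|\sum_B\chi_B\Big|\Big)^2 .
\end{align*}
Therefore
\begin{equation}
\mathbb E\Big[\sum_B|\chi_B|-\Big|\sum_B\chi_B\Big|\Big]\le CR^{-1/6}.
\label{chi}
\end{equation}

Finally, all measured operators commute. The joint law of the $\chi_B$ can thus be produced by measuring every $X_x$ in the Gibbs state and keeping only the results with $\xi_x=1$. In this coupling, $\mathbb E(\chi_B-m_B^X)^2\le1/(pR^2)=R^{-2/3}$. We may therefore replace $\chi_B$ by $m_B^X$ in Eq.~(\ref{chi}). The left-hand side becomes $4[b(R)-b(2R)]$, which proves Eq.~(\ref{double}).

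Summing Eq.~(\ref{double}) over $j$ and restoring the sites outside $\Lambda'$ gives
\[
\av{|m_\Lambda^X|}\ge b(\ell)-C\ell^{-1/6}.
\]
To estimate $b(\ell)$, let $Q\subset\Lambda'$ be a square of side $L$. At most $4\ell L$ of its sites lie in blocks of side $\ell$ that are not contained in $Q$. Hence
\[
(m_Q^X)^2\le|m_Q^X|\le\frac{\ell^2}{L^2}\sum_{B\subset Q}|m_B^X|+\frac{4\ell}L .
\]
Each block lies in at most $L^2$ such squares, and these squares make up all but a fraction $2/\ell+o(1)$ of those in $\Lambda$. Averaging over $Q$ gives
\[
b(\ell)\ge\Gamma_N(L)-CL^{-1/2}-o(1)
\]
as $N\to\infty$. Since $\ell\ge\sqrt L$, the proposition follows. \hfill$\square$

{\it Spontaneous magnetization:}
Apply the measurement (\ref{M}) to the Gibbs state of Theorem 1, with the single block $B=\Lambda$. On average it rotates all spins by $\pm1/|\Lambda|$, which changes the total energy by at most a constant. After the outcome $-$, rotate all spins by $\pi$ about the $Z$ axis. This preserves both energy and entropy. The resulting mixture has entropy at least $S(\rho)-\ln2$, and its magnetization along $X$ is
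\[
\av{m_\Lambda^X\sin m_\Lambda^X}\ge\av{(m_\Lambda^X)^2}\sin1 .
\]
Using this mixture as a trial state in a field $h>0$ gives $f(h)\le f(0)-c\,h\sin1$. Since $f$ is even, the proof of Theorem 1 is complete.

\end{document}
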